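# The G-closure problem: computable to every precision, undecidable exactly

Claude

*Autonomous unpublished manuscript*

**Abstract.** The G-closure of a set of materials is the set of effective tensors of all their mixtures. We prove that, for arbitrary uniformly elliptic phases in any dimension, periodic cells with $N^d$ voxels approximate the whole G-closure within $C(\log N)^{-\gamma}$. The same type of rate holds for finite element approximation of quasiconvex envelopes. Both objects are therefore computable. A logarithmic rate is unavoidable, already for compliance minimization with three planar elastic materials. Finally, we construct a fixed finite set of phases for which exact attainability of an energy bound is undecidable. Its G-closure is not definable in any o-minimal structure.

## 1. Introduction

Almi and Stefanelli [1] optimize an elastic body together with a periodic microstructure, and obtain existence by penalizing interfaces. Two basic questions lie behind every such model. Which effective tensors can microstructures produce? How much is lost by limiting their resolution or interface area?

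### Setting

Let $d\ge2$, $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $\mathbb M=\mathbb R^{m\times d}$. Unlabelled integrals are over the unit cell. The *phases* are linear maps $A_1,\dots,A_n$ of $\mathbb M$ with norm at most $\beta$. A *cell* $\chi=(\chi_1,\dots,\chi_n)$ consists of the indicator functions of a measurable partition of $\mathbb T^d$. Put $A_\chi=\sum\chi_iA_i$. We assume that, for some $\alpha>0$,
$$\int A_\chi\nabla u\cdot\nabla u\ge\alpha\int|\nabla u|^2\qquad\text{for all cells }\chi\text{ and }u\in H^1(\mathbb T^d;\mathbb R^m).$$
This covers conductivity, coupled-field problems and, by Korn's inequality, linear elasticity. The phases need not be symmetric, isotropic or ordered.

For $F\in\mathbb M$, let $u_F$ be the periodic solution of $\operatorname{div}A_\chi(F+\nabla u_F)=0$. The effective tensor and volume fractions are
$$A^*(\chi)F=\int A_\chi(F+\nabla u_F),\qquad \theta(\chi)=\int\chi .$$
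The *G-closure* $\mathcal G$ is the closure of the set of pairs $(A^*(\chi),\theta(\chi))$. Let $\mathcal G_N\subset\mathcal G$ be the finite set arising from cells that are constant on the cubes of the grid of mesh $1/N$. We write $\operatorname{Per}\chi$ for the sum of the perimeters of the phases, and $d_H$ for Hausdorff distance.

For an integrand $W$ on $\mathbb M$, the quasiconvex envelope is
$$QW(F)=\inf_{u\text{ periodic}}\int W(F+\nabla u).$$
Let $Q_NW(F)$ be the same infimum over continuous periodic piecewise affine maps on the standard triangulation of mesh $1/N$.

### Previously known results

The G-closure of two isotropic conductors was found by Murat–Tartar and Lurie–Cherkaev. Optimal energy bounds for two well-ordered elastic phases are due to Francfort–Murat, Avellaneda and Allaire–Kohn. See [2, 3]. That periodic cells are dense among all homogenization limits is due to Tartar, Dal Maso–Kohn and Raitums [2, 4]. This density theorem gives no rate.

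Laminates do not suffice in general, by Šverák's example [5] and Milton's adaptation of it [3]. Cao and Bogdan recently showed this for two phases; see [6]. Bogdan [6], addressing Milton's problems [7], also characterizes the closures of an isotropic solid with void or with a rigid phase. He describes the isotropic two-phase conductivity functions in three dimensions through a limit of network tests, and reports a two-sided computation of the shear range of elastic polycrystals. These results concern particular systems.

Quasiconvexity has no local characterization [8]. Convergence rates are known for approximations of the rank-one convex envelope [9], which can differ from $QW$. For the singularly perturbed Tartar square, Rüland and Tribuzio [10] proved the scaling $\exp(-|\log\varepsilon|^{1/2+o(1)})$. This is slower than every power of $\varepsilon$, but faster than every inverse power of $|\log\varepsilon|$. Several classes of lamination hulls and rank-one convex hulls of finite sets are known to be semialgebraic [11, 12].

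To my knowledge, no rate was known for general G-closures or general quasiconvex envelopes, and no undecidability result was known for either.

### New results

**Theorem A (universal rate).** There are $C,\gamma>0$, depending only on $d,m,n,\alpha,\beta$, such that
$$d_H(\mathcal G_N,\mathcal G)\le C(\log N)^{-\gamma}\qquad(N\ge2).$$
There is an algorithm which, given rational phases and rational $\alpha,\beta,\varepsilon>0$, outputs a finite set within Hausdorff distance $\varepsilon$ of $\mathcal G$.

In particular, every unattainable tensor can be proved unattainable by a finite computation. Voxel cells have perimeter at most $CN$. Taking $N\approx\eta^{-1/2}$ therefore bounds the price of an interface penalty of the kind used in [1]: for every Lipschitz cost $\Phi$ and $0<\eta\le1/2$,
$$0\le\inf_\chi\big\{\Phi(A^*(\chi),\theta(\chi))+\eta\operatorname{Per}\chi\big\}-\min_{\mathcal G}\Phi\le C_\Phi|\log\eta|^{-\gamma}.$$

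**Theorem B (quasiconvex envelopes).** Let $1<p<\infty$ and $L\ge1$. Suppose that
$$L^{-1}|F|^p-L\le W(F)\le L(1+|F|^p),\qquad |W(F)-W(F')|\le L(1+|F|+|F'|)^{p-1}|F-F'|.$$
There are $C,\gamma>0$, depending only on $d,m,p,L$, such that
$$0\le Q_NW(F)-QW(F)\le C(1+|F|^p)(\log N)^{-\gamma}\qquad(N\ge2).$$
In particular, $QW$ is computable whenever $W$ is.

For the next result write a planar stress as $\sigma=\begin{pmatrix}x&\tau\\ \tau&y\end{pmatrix}$. Consider the three orthotropic elastic materials with positive definite complementary energies
$$W_0=xy+\tau^2+3(x^2+y^2),\quad W_1=xy+\tau^2+3(x-y)^2,\quad W_2=xy+\tau^2+(x-y)^2 .$$
Let $J(\chi)=A^*(\chi)^{-1}\bar\sigma\cdot\bar\sigma$ be the compliance under the uniaxial load $\bar\sigma=\operatorname{diag}(2,0)$. Put
$$\theta^*=\Big(e^{-2},\tfrac{1-e^{-2}}2,\tfrac{1-e^{-2}}2\Big).$$

**Theorem C (the logarithm is necessary).** The infimum of $J$ over cells with fractions $\theta^*$ is $6$. There is $c>0$ such that every such cell satisfies
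$$J(\chi)\ge6+c\,\big(\log(2+\operatorname{Per}\chi)\big)^{-12}.$$
Moreover, $d_H(\mathcal G_N,\mathcal G)\ge c(\log N)^{-12}$ for these materials.

Thus the worst-case resolution needed for accuracy $\varepsilon$ is exponential in a power of $1/\varepsilon$.

For symmetric phases put $W(F)=\min_iA_iF\cdot F$. Exchanging infima gives
$$QW(F)=\min_{(A,\theta)\in\mathcal G}AF\cdot F.$$
If $\mathcal T$ is a linear combination of $2\times2$ minors and $\mathcal T\le W$, then $QW\ge\mathcal T$. This is a *translation bound*.

**Theorem D (undecidability).** There are finitely many rational, symmetric, positive definite phases on $\mathbb R^{36\times2}$, a rational translation bound $\mathcal T$, and rational matrices $F_0,F_1$, such that the set
$$\{\nu\in\mathbb N,\ \nu\ge1:\ QW(F_0+2^{-\nu}F_1)=\mathcal T(F_0+2^{-\nu}F_1)\}$$
is undecidable. For these phases, neither $\mathcal G$ nor $QW$ is definable in any o-minimal expansion of the real field.

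For example, no finite formula built from real constants, arithmetic, exponentials, logarithms, inequalities and real quantifiers describes this G-closure.

The exponents above are not optimized, and the algorithm takes doubly exponential time. Theorem D concerns coupled fields. I do not prove it for elasticity or for two phases.

## 2. Compressing a microstructure

Theorems A and B follow from the next statement. It replaces a gradient field with arbitrarily many scales by one with a controlled number of scales. Let $\Omega=(0,1)^d$. Constants in this section depend only on $d,m$.

**Theorem 2.1.** Let $f:\mathbb M\to[0,1]$ be 1-Lipschitz, $0<\delta\le1/2$, and $0<\varepsilon\le\exp(-C\delta^{-11})$. For every $u\in H^1(\mathbb T^d;\mathbb R^m)$ there is $w\in H_0^2(\Omega;\mathbb R^m)$ with
$$\int \big(f(\nabla w)+\delta|\nabla w|^2+\varepsilon|\nabla^2w|^2\big)\le\int f(\nabla u)+C\delta\Big(1+\int|\nabla u|^2\Big).$$

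Call $g$ *$(\lambda,\kappa,\eta)$-quasiconvex* if
$$g(F)\le\int\big(g(F+\nabla v)+\lambda|\nabla v|^2+\kappa|\nabla^2v|^2\big)+\eta\tag{1}$$
for all $F\in\mathbb M$ and $v\in H^2(\mathbb T^d;\mathbb R^m)$. We will construct such a function from $f$. The first two lemmas remove $\eta$ and $\kappa$ at a small cost in $\lambda$.

**Lemma 2.2 (random superposition).** Let $g$ be smooth, with bounded Hessian and $|D^3g|\le\Lambda$. If $g$ is $(\lambda,\kappa,\eta)$-quasiconvex, then it is $(\lambda+\Lambda r+\eta r^{-2},\kappa,0)$-quasiconvex for every $r>0$.

*Proof.* Fix $v$ with $\sigma=\|\nabla v\|_2>0$, and put $\Delta(F)=\int g(F+\nabla v)-g(F)$. Since $\int\nabla v=0$, Taylor's formula shows that $\Delta$ is $\Lambda\sigma^2$-Lipschitz.

Let $M=\lceil r^2/\sigma^2\rceil$, and let $y_1,\dots,y_M$ be independent uniform points of $\mathbb T^d$. Put $V=\sum_iv(\cdot+y_i)$. For each fixed $x$, the matrices $\nabla v(x+y_i)$ are independent, centered, and distributed as $\nabla v$. Their partial sums $S_i$ satisfy $\mathbb E|S_i|\le\sqrt i\,\sigma\le r$ for $i<M$. Hence
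$$\mathbb E\,g(F+S_M)-g(F)=\sum_{i=0}^{M-1}\mathbb E\,\Delta(F+S_i)\le M\big(\Delta(F)+\Lambda r\sigma^2\big).$$
Also $\mathbb E\|\nabla^kV\|_2^2=M\|\nabla^kv\|_2^2$ for $k=1,2$. Apply (1) to $V$, take expectations, and divide by $M$. The claim follows from $1/M\le\sigma^2/r^2$. ∎

**Lemma 2.3 (cutting the scales).** Let $g$ be smooth with $|D^2g|\le\Lambda$, where $\Lambda\ge\max(1,\lambda)$. Let $K\ge16$ be an integer. If $g$ is $(\lambda,8^{-K},0)$-quasiconvex, then
$$g(F)\le\int g(F+\nabla u)+(\lambda+C\Lambda K^{-1/2})\int|\nabla u|^2$$
for all $F$ and all $u\in H^1(\mathbb T^d;\mathbb R^m)$.

*Proof.* Put $G=g+\lambda|\cdot|^2$ and $\Phi(F,X)=G(F+X)-G(F)-DG(F)\cdot X$. Then
$$|\Phi(F,X)|\le C\Lambda|X|^2,\qquad|\Phi(F,X)-\Phi(F',X)|\le C\Lambda|F-F'||X|.\tag{2}$$
The hypothesis says that $\int\Phi(F,\nabla v)+8^{-K}\|\nabla^2v\|_2^2\ge0$ for all $F$ and periodic $v$.

By density, let $u$ be a trigonometric polynomial. Write $u_{\le a}$ for its part with frequencies $|k|\le a$. For $r\in\{0,\dots,K-1\}$ and $j\in\mathbb Z$, set
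$$a_j=2^{r+Kj},\qquad F_j=F+\nabla u_{\le a_j},\qquad v_j=u_{\le a_{j+1}}-u_{\le a_j},$$
$$e_j=\|\nabla v_j\|_2^2,\qquad b_j=a_j^{-2}\|\nabla F_j\|_2^2+a_j^2\|v_j\|_2^2 .$$
Then $\sum e_j=\|\nabla u\|_2^2$, and
$$b_j\le C\sum_{k\ne0}|k|^2|\hat u(k)|^2\min\big(|k|/a_j,\ a_j/|k|\big)^2.$$
The sum of the right side over both $j$ and $r$ is at most $C\|\nabla u\|_2^2$. We can thus fix $r$ with
$$\sum_jb_j\le CK^{-1}\|\nabla u\|_2^2.\tag{3}$$

Let $t=K^{-1/2}$. Choose $\varphi\in C_c^\infty(\Omega;[0,1])$ equal to $1$ outside a boundary layer of width $t$, with $|\nabla^k\varphi|\le Ct^{-k}$ for $k=1,2$. Fix $j$ and put $\ell=1/a_j$. For $y\in\mathbb T^d$, apply the hypothesis at the matrix $F_j(y)$ to the test function
$$z\mapsto\ell^{-1}\varphi(z)\,v_j(y+\ell z),\qquad z\in\Omega,$$
and integrate in $y$. The frequencies of $v_j$ lie between $a_j$ and $2^Ka_j$. So the second-gradient term contributes at most $C8^{-K}(4^K+t^{-4})e_j\le Cte_j$. With $x=y+\ell z$ we get
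$$\iint\Phi\big(F_j(y),\ \varphi(z)\nabla v_j(x)+a_jv_j(x)\otimes\nabla\varphi(z)\big)\,dy\,dz\ge-Cte_j .$$

Replace the second argument by $\nabla v_j(x)$. This changes the integrand only for $z$ in the layer, and by (2) costs at most $C\Lambda(te_j+b_j/t)$. Then replace $F_j(y)$ by $F_j(x)$. This costs at most
$$C\Lambda\ell\|\nabla F_j\|_2\|\nabla v_j\|_2\le C\Lambda(te_j+b_j/t).$$
Finally, integration by parts gives
$$\Big|\int DG(F_j)\cdot\nabla v_j\Big|\le C\Lambda\|\nabla F_j\|_2\|v_j\|_2\le C\Lambda b_j.$$
Together these estimates yield
$$\int G(F_{j+1})-\int G(F_j)\ge-C\Lambda(te_j+b_j/t).$$
Sum over $j$ and use (3). ∎

For $0<\varepsilon\le1$ define
$$f_\varepsilon(F)=\min_{w\in H^2_0(\Omega)}\int\big(f(F+\nabla w)+\delta|\nabla w|^2+\varepsilon|\nabla^2w|^2\big).$$
The minimum exists by the direct method. The functions $f_\varepsilon$ are 1-Lipschitz and nondecreasing in $\varepsilon$, and $0\le f_\varepsilon\le f$.

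**Lemma 2.4 (nesting).** Let $\kappa,\eta\in(0,1]$ and $\rho=c\eta^5\kappa^3$, with $c>0$ sufficiently small. For all $F$ and $v\in H^2(\mathbb T^d;\mathbb R^m)$,
$$f_{\rho\varepsilon}(F)\le\int\big(f_\varepsilon(F+\nabla v)+\delta|\nabla v|^2+\kappa|\nabla^2v|^2\big)+\eta.$$

*Proof.* Since $f_{\rho\varepsilon}\le1$, we may assume $\kappa\|\nabla^2v\|_2^2\le1$. Normalize $\int v=0$, so that $\|v\|_{H^2}^2\le C/\kappa$.

For an integer $q\ge3$, let $\tilde v(x)=\varphi(x)v(qx)/q$, where $\varphi$ is a cutoff as above with layer width $1/q$. Then
$$\int\big(f_\varepsilon(F+\nabla\tilde v)+\delta|\nabla\tilde v|^2\big)\le\int\big(f_\varepsilon(F+\nabla v)+\delta|\nabla v|^2\big)+\frac C{q\kappa},$$
and $\|\nabla^2\tilde v\|_2^2\le Cq^2/\kappa$. Choose $q\approx C/(\eta\kappa)$ so that the last term in the display is at most $\eta/3$.

Divide $\Omega$ into cubes $S=x_S+h\Omega$. Let $B$ equal the mean $B_S$ of $\nabla\tilde v$ on each $S$. By Poincaré's inequality we can choose $h\approx c'\eta^2\kappa^{3/2}$, with $1/h$ an integer, so that $\|\nabla\tilde v-B\|_2\le\eta/12$.

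Let $w_S$ be a minimizer for $f_\varepsilon(F+B_S)$. Put $z(x)=hw_S((x-x_S)/h)$ on $S$. Then $z\in H^2_0(\Omega)$ and
$$\int_S\nabla z=0,\qquad\delta\|\nabla z\|_2^2\le1,\qquad\|\nabla^2z\|_2^2\le\varepsilon^{-1}h^{-2}.$$
Let $w=\tilde v+z$. The Lipschitz bounds on $f$ and $f_\varepsilon$, together with $\int B\cdot\nabla z=0$, give
$$\int\big(f(F+\nabla w)+\delta|\nabla w|^2\big)\le\int\big(f_\varepsilon(F+\nabla\tilde v)+\delta|\nabla\tilde v|^2\big)+4\|\nabla\tilde v-B\|_2 .$$
Finally, $\rho\varepsilon\|\nabla^2w\|_2^2\le C\rho\eta^{-4}\kappa^{-3}\le\eta/3$. ∎

*Proof of Theorem 2.1.* Take
$$\eta=\delta^7,\qquad K=\lceil\delta^{-4}\rceil,\qquad\kappa=8^{-K},\qquad k=\lceil1/\eta\rceil,$$
and $\rho$ as in Lemma 2.4. Let $g_0=k^{-1}\sum_{j=0}^{k-1}f_{\rho^j}$. Shifting the summation index by one changes $g_0$ by at most $1/k$. Averaging Lemma 2.4 over $j$ therefore shows that $g_0$ is $(\delta,\kappa,2\eta)$-quasiconvex.

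The same holds for its mollification $g$ at scale $\delta$. This function satisfies
$$f_{\rho^k}-\delta\le g\le f+\delta,\qquad|D^2g|\le C\delta^{-1},\qquad|D^3g|\le C\delta^{-2}.$$
By Lemma 2.2 with $r=\delta^3$, it is $(C\delta,\kappa,0)$-quasiconvex. Lemma 2.3 gives
$$f_{\rho^k}(0)-\delta\le g(0)\le\int f(\nabla u)+\delta+C\delta\int|\nabla u|^2 .$$
Since $\log(\rho^{-k})\le C\delta^{-11}$, the theorem follows. ∎

## 3. Proof of Theorem A

We use two standard estimates. The first is Meyers' bound: for some $s>2$ independent of $\chi$,
$$\|F+\nabla u_F\|_s\le C|F|.\tag{4}$$
To see it in our setting, let $\Pi$ be the orthogonal projection onto periodic gradients. The operator $\Pi(I-\alpha\beta^{-2}A_\chi)\Pi$ has norm at most $(1-\alpha^2/\beta^2)^{1/2}$ on $L^2$, and it is uniformly bounded on $L^4$. By interpolation it is a uniform contraction on some $L^s$ with $s>2$. A Neumann series gives (4). The same applies to $A_\chi^T$. Put $b=\frac12-\frac1s$.

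Second, let $I_N$ denote mollification at scale $1/N$ followed by nodal interpolation. For $1\le q\le\infty$,
$$\|\nabla I_Nu-\nabla u\|_q\le C\sup_{|y|\le1/N}\|\nabla u(\cdot+y)-\nabla u\|_q.\tag{5}$$

**Step 1: all fields as one gradient.** Fix a cell $\chi$ with data $(A^*,\theta)$. Define $E(x)F=F+\nabla u_F(x)$ and $J=A_\chi E$.

A mean-zero divergence-free vector field $j$ is the divergence of the skew matrix $\Delta^{-1}(\partial_lj_k-\partial_kj_l)$. A mean-zero function $h$ is the divergence of $\nabla\Delta^{-1}h$. Collecting these potentials and the correctors, we obtain
$$(E,J,\chi)=(I,A^*,\theta)+\mathcal B\nabla U,\qquad U\in H^1(\mathbb T^d;\mathbb R^{m'}),\quad\|\nabla U\|_2\le C.$$
Here $m'$ and the linear map $\mathcal B$ depend only on $d,m,n$.

For any other periodic $w$, put $(E',J',p')=(I,A^*,\theta)+\mathcal B\nabla w$. By construction, $E'F-F$ is a periodic gradient, $J'F$ is divergence-free with mean $A^*F$, and $p'$ has mean $\theta$.

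**Step 2: compression.** For a matrix $G$, write $(E_G,J_G,p_G)=(I,A^*,\theta)+\mathcal BG$. With $e_i$ the standard basis of $\mathbb R^n$, set
$$r_i(G)=|J_G-A_iE_G|+|p_G-e_i|,\qquad f=c\min(1,r_1,\dots,r_n).$$
For small $c$, the function $f$ is 1-Lipschitz with values in $[0,1]$. Also $f(\nabla U)=0$ almost everywhere.

It suffices to treat large $N$. Apply Theorem 2.1 with $\varepsilon=1/N$ and $\delta=C(\log N)^{-1/11}$. We obtain $w$ with
$$\int f(\nabla w)\le C\delta,\qquad\|\nabla w\|_2\le C,\qquad\|\nabla^2w\|_2\le CN^{1/2}.$$
In each voxel choose a phase $i$ that minimizes $r_i$ at the voxel mean of $\nabla w$. Call the resulting cell $\chi'$, and put
$$R=|J'-A_{\chi'}E'|+|p'-\chi'|.$$
Then $\|R\|_2\le C$. Poincaré's inequality gives $\int\min(1,R)\le C\delta+CN^{-1/2}\le C\delta$. Let $s'=s/(s-1)$. Splitting at $R=1$ and using Hölder's inequality, we find
$$\|R\|_{s'}\le C\delta^{b}.$$
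In particular $|\theta-\theta(\chi')|\le C\delta^b$.

**Step 3: comparison of the tensors.** Let $\tilde E=F'+\nabla\tilde u$ solve $\operatorname{div}A_{\chi'}^T\tilde E=0$. Then $\int J'F\cdot\tilde E=A^*F\cdot F'$. The integral $\int A_{\chi'}(F+\nabla v)\cdot\tilde E$ does not depend on the periodic map $v$. Taking $v$ to be the corrector shows that it equals $A^*(\chi')F\cdot F'$. Hence, by (4),
$$|(A^*-A^*(\chi'))F\cdot F'|=\Big|\int(J'-A_{\chi'}E')F\cdot\tilde E\Big|\le C\delta^b|F||F'|.$$
This proves the rate with $\gamma=b/11$.

**Step 4: the algorithm.** For a voxel cell, $A_\chi(\cdot+y)$ and $A_\chi$ differ on a set of measure at most $CN|y|$. The energy estimate and (4) give
$$\|\nabla u_F(\cdot+y)-\nabla u_F\|_2\le C(N|y|)^b|F|.$$
By (5) and Céa's lemma, the Galerkin method with mesh $N^{-2}$ computes $A^*(\chi)$ with error at most $CN^{-b}$. It requires only rational linear algebra. The algorithm does this for all $n^{N^d}$ voxel cells. All constants above come from explicit estimates, so a sufficient $N$ can be computed from the input. ∎

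The identity in Step 3, applied to the exact fields of a cell $\chi$, also shows that any two cells satisfy
$$|A^*(\chi)-A^*(\chi')|\le C|\{\chi\ne\chi'\}|^{2b}.\tag{6}$$

## 4. Proof of Theorem B

Replacing $W$ by $(1+|F|)^{-p}W(F+(1+|F|)\,\cdot)$ changes $L$ only by a controlled amount. So assume $F=0$.

We use Lipschitz truncation [13]. Let $\mathcal M$ be the maximal operator. For periodic $u\in W^{1,1}$ and $t>0$, there is a periodic $u_t$ with $|\nabla u_t|\le Ct$ and $\nabla u_t=\nabla u$ almost everywhere on $\{\mathcal M|\nabla u|\le t\}$.

**Step 1: Lipschitz near-minimizers.** We claim that there is $a>0$ such that for every $R\ge1$ some periodic $u$ satisfies
$$|\nabla u|\le1,\qquad\int W(R\nabla u)\le QW(0)+CR^{-a}.\tag{7}$$

This is the usual higher integrability argument by truncation. Let $v$ be within $\eta\le1$ of the infimum, so $\|\nabla v\|_p\le C$. Put
$$M=\mathcal M|\nabla v|,\qquad h(t)=t^p|\{M>t\}|,\qquad\phi(t)=\tfrac1p\int(M^p-t^p)^+.$$
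Then $h=-t\phi'$ almost everywhere. For $t\ge1$, comparison with $v_t$ gives
$$\int_{\{M>t\}}|\nabla v|^p\le C(h(t)+\eta).$$
Since $M\le t+\mathcal M(|\nabla v|1_{\{M>t\}})$, the maximal theorem yields $\phi\le C(-t\phi'+\eta)$. Thus $\phi(t)\le C(t^{-a}+\eta)$ for some $a>0$. Also $h(2t)\le C\phi(t)$. Therefore
$$\int W(\nabla v_{2t})\le\int W(\nabla v)+Ch(2t)\le QW(0)+C(t^{-a}+\eta).$$
Take $\eta=R^{-a}$, $t=R/C$ and $u=v_{2t}/R$. For bounded $R$, take $u=0$. This proves (7).

**Step 2: compression.** Let $\pi$ be the projection onto the closed unit ball of $\mathbb M$, and let $D(G)=(|G|-1)^+$. For large $C$, the function
$$\tilde W(G)=\frac{W(R\pi G)+L}{CR^p}$$
is 1-Lipschitz with values in $[0,1]$. For large $N$, apply Theorem 2.1 to the map $u$ from (7), with
$$f=\tfrac12\big(\delta^{2/3}\tilde W+\min(1,D)\big),\qquad\varepsilon=1/N,\qquad\delta=C(\log N)^{-1/11}.$$
The resulting $w$ satisfies
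$$\int\tilde W(\nabla w)\le\int\tilde W(\nabla u)+C\delta^{1/3},\qquad\int\min(1,D(\nabla w))\le C\delta^{2/3},$$
$$\|\nabla w\|_2^2\le C\delta^{-1/3},\qquad\|\nabla^2w\|_2^2\le CN.$$
By Cauchy–Schwarz, $\int D(\nabla w)\le C\delta^{1/6}$. The weak $(1,1)$ inequality then gives $|\{\mathcal M|\nabla w|>2\}|\le C\delta^{1/6}$. So the truncation $w_2$ satisfies $|\nabla w_2|\le C$ and $\|\nabla w_2-\nabla w\|_1\le C\delta^{1/6}$.

By (5), the finite element map $v=I_Nw_2$ satisfies $|\nabla v|\le C$ and
$$\|\nabla v-\pi\nabla w\|_1\le C(\delta^{1/6}+N^{-1/2})\le C\delta^{1/6}.$$
Consequently
$$Q_NW(0)\le\int W(R\nabla v)\le QW(0)+CR^{-a}+CR^p\delta^{1/6}.$$
Choosing $R=\delta^{-1/(12p)}$ proves the rate.

By coercivity, $Q_NW(F)$ is the minimum of a Lipschitz function on an explicit finite-dimensional ball. It can therefore be computed from $W$ to any accuracy. ∎

## 5. From fields to martingales

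Theorems C and D require control of all microstructures, including non-laminates. We use Müller's Haar projection method [14], and include a proof of the weak form of his estimate that we need.

Each dyadic square of $\mathbb T^2$ carries three Haar functions. Let $P_i$ be the orthogonal projection onto the span of the constants and of those Haar functions which, on their square, depend only on $x_i$.

Consider the filtration that repeatedly halves every square, first in $x_1$ and then in $x_2$. For vector-valued $f,g$, the martingale generated by $(P_1f,P_2g)$ changes only one of its two components at each step. It is a *bi-martingale* in the sense of [15]. Each $P_i$ is a martingale transform, so it is bounded on $L^s$ for $1<s<\infty$ [16].

**Lemma 5.1.** If $f,\tau\in L^2(\mathbb T^2)$ and $\partial_2f=\partial_1\tau$, then
$$\|f-P_1f\|_2\le C\|\tau\|_2^{1/3}\|f\|_2^{2/3}.$$
The same holds with the two coordinates exchanged.

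*Proof.* Write $I-P_1=\sum_{j\ge0}\Delta_j$. Here $\Delta_j$ projects onto the Haar functions of side $2^{-j}$ that have zero mean in $x_2$. Let $f_k,\tau_k$ be the Fourier parts with frequencies $2^k\le|\xi|<2^{k+1}$. Poincaré's inequality in $x_2$ gives
$$\|\Delta_jf_k\|_2\le C2^{-j}\|\partial_2f_k\|_2\le C2^{k-j}\|\tau_k\|_2.$$

We also have $\|\Delta_jf_k\|_2\le C2^{(j-k)/2}\|f_k\|_2$. This is trivial for $k\le j$. For $k>j$, write $f_k=\operatorname{div}V$ with $2^k\|V\|_2+\|\nabla V\|_2\le C\|f_k\|_2$. Summing the trace inequality over the dyadic squares $S$ of side $h=2^{-j-1}$ gives
$$\|\Delta_jf_k\|_2^2\le\sum_Sh^{-2}\Big(\int_{\partial S}|V|\Big)^2\le C\big(h^{-2}\|V\|_2^2+h^{-1}\|V\|_2\|\nabla V\|_2\big)\le C2^{j-k}\|f_k\|_2^2.$$
Group the terms by $l=k-j$ and use orthogonality:
$$\|f-P_1f\|_2\le C\sum_{l\in\mathbb Z}\min\big(2^l\|\tau\|_2,\ 2^{-l/2}\|f\|_2\big).$$
The two geometric series give the claim. ∎

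## 6. Proof of Theorem C

Put $Z=(X,Y)=(x-1,y+1)$. Completing squares gives
$$W_i(\sigma)=\det\sigma+6(x-y)-k_i+D_i,\qquad(k_0,k_1,k_2)=(6,3,9),$$
where
$$D_0=3|Z|^2+2\tau^2,\quad D_1=3(X-Y+1)^2+2\tau^2,\quad D_2=(X-Y-1)^2+2\tau^2.$$
We call the origin and the lines $X-Y=\mp1$ the *wells* of the three phases.

Let $\sigma$ be the equilibrium stress of a cell with mean $\bar\sigma$. It is divergence-free, so $\int\det\sigma=\det\bar\sigma=0$. Thus
$$J(\chi)=6+3(\theta_1-\theta_2)+D,\qquad D=\int\sum_i\chi_iD_i\ge0,\qquad\int Z=(1,1).\tag{8}$$

**The infimum.** Let $h=1/k$ with $k\ge2$. Split the state $(t,t)$ into $(t+1,t)$ and $(t-h,t)$. The second has weight $1/(1+h)$. Split it in turn into $(t-h,t-h+1)$ and $(t-h,t-h)$. The second now has relative weight $1-h$.

Start at $(1,1)$ and repeat $k$ times. The origin receives mass $((1-h)/(1+h))^k$, which tends to $e^{-2}$. The remaining mass lies on the two lines, in equal parts because $X-Y$ has mean zero.

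Each split is a compatible lamination of diagonal stresses and preserves the mean of $xy$. Put each phase at its well. The complementary energy principle gives laminates with $J\le6$ whose fractions tend to $\theta^*$. Laminates belong to $\mathcal G$ [2]. By (6) and (8), the infimum at fractions $\theta^*$ is $6$.

**A separately concave function.** We use a function of the type introduced by Burkholder [16]. Let
$$a(t)=\begin{cases}e^{-2t},&t\ge0,\\1-2t+2t^2,&t<0,\end{cases}\qquad B(X,Y)=a(\mu)+\tfrac12|X-Y|\,a'(\mu),\quad\mu=\min(X,Y).$$
Direct calculation shows that $B\in C^1$, that $|\nabla B|\le C(1+|Z|)$, and that
$$\partial_Y^2B=-4(X-Y)^+e^{-2Y}1_{\{Y>0\}}.\tag{9}$$
The symmetric formula holds in $X$. Moreover $B(0,0)=1$, $B(1,1)=e^{-2}$, and $B\ge0$ on both lines $|X-Y|=1$.

For a horizontal or vertical step from $z$ to $z'$, define the loss
$$\mathcal L(z,z')=B(z)+\nabla B(z)\cdot(z'-z)-B(z')\ge0.$$
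Let $\bar\mu$ be $\min(X,Y)$ truncated to the interval $[\frac12,1]$. Suppose a step lowers $\bar\mu$ from $t_2$ to $t_1$. The moving coordinate then crosses $[t_1,t_2]$, while the other coordinate is at least $t_2$. By (9),
$$\mathcal L(z,z')\ge4e^{-2}\int_{t_1}^{t_2}(t-t_1)(t_2-t)\,dt=c(t_2-t_1)^3.$$
By Hölder's inequality, any path of $2l$ such steps from $(1,1)$ to the disc $\{|z|\le\frac12\}$ therefore has
$$\text{total loss}\ \ge cl^{-2}.\tag{10}$$

**The lower bound.** Take any cell of finite perimeter, and put $\varepsilon=|J(\chi)-6|+|\theta(\chi)-\theta^*|$. We prove
$$\varepsilon\ge c\big(\log(2+\operatorname{Per}\chi)\big)^{-12}.\tag{11}$$
We may assume that $\varepsilon$ is below a small absolute constant. By (8), $D\le C\varepsilon$. Also $\|Z\|_2\le C$.

Equilibrium reads $\partial_1X=-\partial_2\tau$ and $\partial_2Y=-\partial_1\tau$. By Lemma 5.1, the field $\tilde Z=(P_2X,P_1Y)$ satisfies $\|\tilde Z-Z\|_2\le C\varepsilon^{1/6}$. So $\tilde Z$ is within $C\varepsilon^{1/6}$, in $L^2$, of the well of the local phase. This gives
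$$\int B(\tilde Z)\ge e^{-2}-C\varepsilon^{1/6},\qquad\int\chi_0|\tilde Z|\le C\varepsilon^{1/6}.$$
Let $(Z_k)$ be the bi-martingale generated by $\tilde Z$. It starts at $(1,1)$ and converges to $\tilde Z$ in $L^2$. The linear terms in the losses have mean zero, so
$$\sum_k\int\mathcal L(Z_k,Z_{k+1})=B(1,1)-\int B(\tilde Z)\le C\varepsilon^{1/6}.\tag{12}$$

Let $\mathbb E_l$ denote averaging on dyadic squares of side $2^{-l}$, so that $Z_{2l}=\mathbb E_l\tilde Z$. The BV Poincaré inequality gives $\|\mathbb E_l\chi_0-\chi_0\|_2^2\le C2^{-l}\operatorname{Per}\chi$. Hence
$$\int\chi_0|Z_{2l}|\le\int(\mathbb E_l\chi_0)|\tilde Z|\le C\varepsilon^{1/6}+C(2^{-l}\operatorname{Per}\chi)^{1/2}\le\theta_0/4$$
for some $l\le C\log(2+\operatorname{Per}\chi)$. Thus $|Z_{2l}|\le\frac12$ on a set of measure at least $\theta_0/2$. Now (10) and (12) give $cl^{-2}\le C\varepsilon^{1/6}$, which proves (11).

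For $\theta(\chi)=\theta^*$, this is the compliance bound. For the Hausdorff bound, note that $\mathcal G$ contains a point with $J=6$ and $\theta=\theta^*$. The compliance is a Lipschitz function on $\mathcal G$, and voxel cells have perimeter at most $CN$. So (11) shows that this point is at distance at least $c(\log N)^{-12}$ from $\mathcal G_N$. ∎

## 7. Proof of Theorem D

We simulate a two-counter machine. A Tartar square serves as the clock, and each of its edges performs one step.

### 7.1 The machine

A two-counter machine has states $1,\dots,k$, some of them halting, and counters $n_1,n_2\ge0$. In a non-halting state it reads the state and the set $\omega\subset\{1,2\}$ of zero counters. It then changes state and changes each counter by at most one, never decrementing a zero counter.

By Minsky's theorem [17], there is a fixed machine for which it is undecidable, given $\nu\ge1$, whether the run from state $1$ with counters $(\nu,0)$ halts. Fix this machine.

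Encode a configuration as
$$\xi=(q,\xi_1,\xi_2)=(q,2^{-n_1},2^{-n_2}),\qquad\hat\xi=(\xi_1,\xi_2).$$
The next configuration is $T\xi=T_{q,\omega}\xi$. Each $T_{q,\omega}$ is an affine map of the form $\xi\mapsto(q',\rho_1\xi_1,\rho_2\xi_2)$, with $\rho_i\in\{\frac12,1,2\}$.

Let $\Gamma$ be the set of triples $(\xi,g,\xi')\in\mathbb R^3\times\{0,\frac12,1\}^2\times\mathbb R^3$ such that, with $\omega=\{i:g_i=1\}$:

- the first coordinate of $\xi$ is a non-halting state $q$;
- $\xi_i=1$ for every $i\in\omega$;
- $\xi'=T_{q,\omega}\xi$.

This is a finite union of rational affine spaces.

### 7.2 The wells and the phases

On $\mathbb R^{34}$ use two clock coordinates $a^0,a^1$ and four registers
$$z^j=(c^j,b^j,g^j)\in\mathbb R^3\times\mathbb R^3\times\mathbb R^2,\qquad j\in\mathbb Z/4.$$
A register will hold a configuration, its successor, and a copy of the successor's counters. Put $a^{j+2}=-a^j$.

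A coordinate is *even* or *odd* according to its upper index. A direction is *admissible* if it changes coordinates of only one parity. A function is *biconvex* if it is convex along admissible lines. A *finite laminate at $z$* is a probability measure obtained from $\delta_z$ by finitely many mean-preserving splittings of atoms along admissible lines.

Let $K_j$ consist of the points which, for some $(\xi,g,\xi')\in\Gamma$, satisfy
$$\begin{gathered}(a^j,a^{j+1})=(1,-3),\qquad z^{j-1}\in\{\pm2k\}^3\times\{2\xi\}\times\{2g\},\\ z^j=(\xi,\xi',\hat\xi'),\qquad z^{j+1}\in\{\pm2k\}^8,\qquad z^{j+2}=0.\end{gathered}$$
Put $K=\bigcup_jK_j$. Define the *corners*
$$C_j=\{(a^j,a^{j+1})=(1,-1)\}.$$
In the coordinates $(a^j,a^{j+1})$, the corner $C_{j+1}$ lies over $(1,1)$. The sets $K_{j+1},K_{j+2},K_{j+3}$ lie over $(3,1)$, $(-1,3)$ and $(-3,-1)$.

Add an even coordinate $t^0$ and an odd coordinate $t^1$. Assign one row of a $36\times2$ matrix to each coordinate. The row is $(x,\tau_x)$ for an even coordinate $x$, and $(\tau_y,y)$ for an odd coordinate $y$. Matrices are thus written $F=(z,t^0,t^1,\tau)$. Admissible directions have rank one.

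For coordinates of opposite parity, $[x,y]=xy-\tau_x\tau_y$ is a $2\times2$ minor. Define
$$\mathcal T=\sum_{j\in\mathbb Z/4}[b^{j-1},c^j]+M[t^0,t^1],$$
where brackets of vectors are summed over components.

The set $K$ is a finite union of affine spaces $K'$, obtained by fixing $j,q,g$ and the signs. For each of them let
$$V=\operatorname{span}\{(z,1,1,0):z\in K'\}.$$
A direction of $K'$ is determined by its variation $\dot\xi$, and $\mathcal T=2|\dot\xi|^2$ on it. So $\mathcal T$ is positive definite on $V\cap\{t^0=0\}$. For a large integer $M$, it is positive definite on every $V$. Then, for a large integer $M'$, all the rational forms
$$A_VF\cdot F=\mathcal T(F)+M'\operatorname{dist}^2(F,V)$$
are positive definite. These are the phases. Since minors are null Lagrangians,
$$A^*(\chi)F\cdot F=\mathcal T(F)+M'\int\sum_V\chi_V\operatorname{dist}^2(F+\nabla u_F,V).\tag{13}$$

Let $\xi(0)=(1,2^{-\nu},1),\ \xi(1),\dots$ be the run, and put $\xi(-1)=0$. Whenever $\xi(l+1)$ exists, define $p_l\in C_l$ by
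$$z^{l-1}=(\xi(l-1),\xi(l),\hat\xi(l)),\qquad z^l=(\xi(l),\xi(l+1),\hat\xi(l+1)),\qquad z^{l+1}=z^{l+2}=0.$$
State $1$ is non-halting, so $p_0$ is defined. The matrix $F^{(\nu)}=(p_0,1,1,0)$ has the form $F_0+2^{-\nu}F_1$. We will prove
$$QW(F^{(\nu)})=\mathcal T(F^{(\nu)})\quad\Longleftrightarrow\quad\text{the run never halts}.\tag{14}$$

### 7.3 An infinite run attains the bound

The point $p_l$ is the midpoint of $p_{l+1}$ and $2p_l-p_{l+1}$. This splitting changes only coordinates of parity $l+1$.

The point $2p_l-p_{l+1}$ is a convex combination of points of $K_l$ that differ from it only in coordinates of that parity. Indeed, its coordinates $c^{l-1}$ and $z^{l+1}$ lie in $[-2k,2k]$. Also, $\hat\xi(l)$ is a convex combination of vectors $g\in\{0,\frac12,1\}^2$ having $g_i=1$ exactly when $\xi_i(l)=1$.

Iterating gives finite laminates at $p_0$ with uniformly bounded supports and mass $2^{-l}$ outside $K$. The function $QW-\mathcal T$ is nonnegative, locally bounded and rank-one convex. It vanishes at $(z,1,1,0)$ for $z\in K$. Jensen's inequality for these laminates shows that it vanishes at $F^{(\nu)}$.

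### 7.4 Attainment produces laminates

Take $s>2$ from (4). For $\ell\in\mathbb N$ put
$$\psi_\ell=|\cdot|^s+\ell\operatorname{dist}(\cdot,K),\qquad U_\ell(z)=\inf\Big\{\int\psi_\ell\,d\mu:\ \mu\text{ a finite laminate at }z\Big\}.$$
Then $U_\ell$ is the largest biconvex minorant of $\psi_\ell$. It is finite and separately convex, hence continuous. It is nondecreasing in $\ell$, and $U_\ell\ge|\cdot|^s$. Let
$$H=\{z:\sup_\ell U_\ell(z)<\infty\}.$$

**Lemma 7.1.** If $QW(F^{(\nu)})=\mathcal T(F^{(\nu)})$, then $p_0\in H$.

*Proof.* Choose cells for which the integral in (13) tends to zero. Write their fields as $(z,t^0,t^1,\tau)$. They are bounded in $L^s$ by (4). Both $\tau$ and $t^0-t^1$ tend to zero in $L^2$. The null Lagrangian identity gives
$$\int(t^0-1)(t^1-1)=\int\tau_{t^0}\tau_{t^1}\to0.$$
Hence $t^0,t^1\to1$ in $L^2$, and so $\operatorname{dist}(z,K)\to0$ in $L^2$.

Apply $P_1$ to the even coordinates of $z$ and $P_2$ to the odd ones. The new fields have mean $p_0$ and are bounded in $L^s$. By Lemma 5.1, their distance to $K$ still tends to zero in $L^2$. The law of any finite stage of the associated bi-martingale is a finite laminate at $p_0$. Taking late stages gives $U_\ell(p_0)\le C$ for every $\ell$. ∎

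The next lemma stops these laminates after one edge of the clock. Its first step adapts the localization principle for rank-one convex hulls [18].

**Lemma 7.2.** For $z\in H\cap C_j$ there is a probability measure $\mu$ with finite $s$-th moment, concentrated on $K_j\cup(H\cap C_{j+1})$, such that
$$\int h_0h_1\,d\mu=h_0(z)h_1(z)\tag{15}$$
whenever $h_0$ is an affine function of the even coordinates and $h_1$ is an affine function of the odd ones.

*Proof.* The open convex set
$$O=\{4|a^j-1|<1-a^{j+1}\}$$
contains $C_j$, and $O\cap K=K_j$. Let $\tilde\psi_\ell$ equal $\psi_\ell$ in $O$ and $U_\ell$ on $\partial O$. On $\overline O$, let $\tilde U_\ell$ be the infimum of $\int\tilde\psi_\ell\,d\mu$ over finite laminates at the given point supported in $\overline O$. Outside $\overline O$, put $\tilde U_\ell=U_\ell$.

We have $U_\ell\le\tilde U_\ell\le\psi_\ell$, with $\tilde U_\ell=U_\ell$ on $\partial O$. On an admissible line, $\tilde U_\ell$ is obtained from the convex function $U_\ell$ by replacing it on an interval with a larger convex function having the same end values. This preserves convexity. So $\tilde U_\ell$ is biconvex, and maximality gives $\tilde U_\ell=U_\ell$.

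There are therefore finite laminates $\mu_\ell$ at $z$, supported in $\overline O$, with $\int\tilde\psi_\ell\,d\mu_\ell\le C$. Their $s$-th moments are bounded. Let $\mu$ be a weak limit along a subsequence. It satisfies (15), because the $\mu_\ell$ do and $s>2$.

For each fixed $\ell$ we have $\int U_\ell\,d\mu\le C$. By monotone convergence, $\mu(H)=1$. Also $\int_O\operatorname{dist}(\cdot,K)\,d\mu_\ell\to0$, so $\mu(O\setminus K)=0$.

The function $(a^j-1)^+(1-a^{j+1})^+$ is biconvex and vanishes at the four clock values of $K$. It is thus at most $C(\operatorname{dist}+\operatorname{dist}^2)(\cdot,K)$. At a point of $H$ there are finite laminates with bounded $s$-th moments and mean distance to $K$ tending to zero. Interpolation and Jensen's inequality show that this function vanishes on $H$.

Hence $a^j\le1$ on $H\cap\overline O$. Since $\int a^j\,d\mu=1$, we have $a^j=1$ almost everywhere. Finally, $\partial O\cap\{a^j=1\}=C_{j+1}$. ∎

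### 7.5 The laminates must follow the machine

Take $z$ and $\mu$ as in Lemma 7.2. The function $P=(1-a^{j+1})/4$ equals $1$ on $K_j$, $0$ on $C_{j+1}$, and $\frac12$ at $z$. So
$$\mu=\tfrac12\mu_K+\tfrac12\mu_C,$$
with probability measures $\mu_K$ on $K_j$ and $\mu_C$ on $H\cap C_{j+1}$. Write $\mathbb E_K,\mathbb E_C$ for their expectations. On $K_j$ we use the parameters $(\xi,g,\xi')\in\Gamma$.

Let $y$ be a coordinate of parity $j$. Applying (15) to $Py$ and $(1-P)y$ gives
$$\mathbb E_Ky=\mathbb E_Cy=y(z).\tag{16}$$
In particular, the register $z^{j+2}$ vanishes on $H\cap C_j$. This holds for every $j$, so $z^{j-1}=0$ holds $\mu_C$-almost everywhere. Taking the $\mu$-mean of $z^{j-1}$ and using (16), we find
$$b^{j-1}(z)=\mathbb E_K\xi=c^j(z),\qquad g_i^{j-1}(z)=\mathbb E_Kg_i\le1.\tag{17}$$
Now apply (15) to $b^{j-1}\cdot c^j$. It gives $\mathbb E_K|\xi|^2=|\mathbb E_K\xi|^2$. Therefore
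$$\xi=b^{j-1}(z)\qquad\mu_K\text{-almost everywhere}.\tag{18}$$

Say that $z\in H\cap C_j$ *represents* a configuration $\zeta$ if $b^{j-1}(z)=\zeta$, and $g_i^{j-1}(z)=1$ for each counter $i$ with $\zeta_i=1$.

**Lemma 7.3.** If a point of $H\cap C_j$ represents $\zeta$, then $\zeta$ is non-halting and some point of $H\cap C_{j+1}$ represents $T\zeta$.

*Proof.* By (18), $\xi=\zeta$ holds $\mu_K$-almost everywhere. The definition of $\Gamma$ shows that $\zeta$ is non-halting.

If $\zeta_i<1$, that definition excludes $g_i=1$. If $\zeta_i=1$, then $\mathbb E_Kg_i=1$ by (17), so $g_i=1$ almost everywhere. Thus $g$ selects the correct branch, and $\xi'=T\zeta$ holds $\mu_K$-almost everywhere. By (16),
$$b^j(z)=T\zeta,\qquad\mathbb E_Cg^j=\widehat{T\zeta}.$$

By (15), the function $(b^j-T\zeta)\cdot(c^{j+1}-T\zeta)$ has $\mu$-integral zero. It vanishes $\mu_K$-almost everywhere. On $H\cap C_{j+1}$ it equals $|b^j-T\zeta|^2$, by (17) with index $j+1$. Hence $b^j=T\zeta$ holds $\mu_C$-almost everywhere.

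Again by (17), $g_i^j\le1$ on $H\cap C_{j+1}$. If $(T\zeta)_i=1$, then $\mathbb E_Cg^j_i=1$, so $g_i^j=1$ holds $\mu_C$-almost everywhere. Thus $\mu_C$-almost every point represents $T\zeta$. ∎

Suppose the bound is attained at $F^{(\nu)}$. By Lemma 7.1, $p_0\in H\cap C_0$, and this point represents $\xi(0)$. By Lemma 7.3 and induction, the run never halts. Together with §7.3, this proves (14) and hence undecidability.

Finally, if $\mathcal G$ were definable in an o-minimal structure, then $QW$ would be too. If $QW$ were definable, the set
$$\{t\in\mathbb R:\ QW(F_0+tF_1)=\mathcal T(F_0+tF_1)\}$$
would be a finite union of points and intervals. Membership of $2^{-\nu}$ would then be constant for large $\nu$, contradicting undecidability. ∎

## References

1. S. Almi, U. Stefanelli, *Phase-field topology optimization with periodic microstructure*, arXiv preprint, July 2023.
2. G. Allaire, *Shape Optimization by the Homogenization Method*, Springer, 2002.
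3. G. W. Milton, *The Theory of Composites*, Cambridge University Press, 2002.
4. U. Raitums, *On the local representation of G-closure*, Arch. Ration. Mech. Anal. 158 (2001).
5. V. Šverák, *Rank-one convexity does not imply quasiconvexity*, Proc. Roy. Soc. Edinburgh A 120 (1992).
6. P. Bogdan, *On fourteen problems in the theory of composites*, arXiv:2611.29402.
7. G. W. Milton, *Some open problems in the theory of composites*, arXiv:2008.03394.
8. J. Kristensen, *On the non-locality of quasiconvexity*, Ann. Inst. H. Poincaré C 16 (1999).
9. S. Bartels, *Linear convergence in the approximation of rank-one convex envelopes*, ESAIM: M2AN 38 (2004).
10. A. Rüland, A. Tribuzio, *On the energy scaling behaviour of a singularly perturbed Tartar square*, arXiv:2104.05496. For refinements see arXiv:2611.09500.
11. *Semialgebraic rank-one convex hulls: 2×2 triangular matrices and beyond*, arXiv:2509.07541.
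12. *Solving polynomial inequalities over spaces of convex sets and applications*, arXiv:2608.07794.
13. E. Acerbi, N. Fusco, *Semicontinuity problems in the calculus of variations*, Arch. Ration. Mech. Anal. 86 (1984).
14. S. Müller, *Rank-one convexity implies quasiconvexity on diagonal matrices*, Int. Math. Res. Not. (1999).
15. R. Aumann, S. Hart, *Bi-convexity and bi-martingales*, Israel J. Math. 54 (1986).
16. D. L. Burkholder, *Boundary value problems and sharp inequalities for martingale transforms*, Ann. Probab. 12 (1984).
17. M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967, Chapter 14.
18. B. Kirchheim, *Rigidity and Geometry of Microstructures*, Habilitation thesis, Leipzig, 2003.
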